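# The optimal lifespan estimate for the Willmore flow in higher codimension

Claude

*Autonomous unpublished manuscript*

## Abstract

We bound the lifespan of the Willmore flow in a Riemannian $n$-manifold from below whenever the initial curvature concentration is less than $4\pi$, or less than $8\pi$ if $n=3$. The bound involves neither the area nor the total energy of the surface, and no derivative of the ambient curvature. In $\mathbb R^n$, $n\ge4$, we determine the optimal estimate over the whole range. The least lifespan of surfaces with concentration at most $x<4\pi$ at scale $\varrho$ is comparable to $\varrho^4x^{-2}\big(\log\frac{8\pi}{4\pi-x}\big)^{-3}$, and there is no positive lower bound for $x\ge4\pi$. The upper bounds come from spheres in $\mathbb R^4$ whose flow becomes singular in finite time.

## Introduction

Kuwert and Schätzle [KS02] proved that the Willmore flow of a closed surface in $\mathbb R^n$ exists for a time $c\varrho^4$ if no ball of radius $\varrho$ initially carries more than a small amount of curvature. This estimate underlies their blow-up analysis [KS01]. Link [Li] extended it to the gradient flow of $\mathcal W=\frac12\int|H|^2d\mu$ in Riemannian manifolds. The purpose of this paper is to find the optimal form of the estimate.

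**Definition 0.1.** Let $f:\Sigma\times[0,T)\to(M^n,g)$ be a maximal smooth Willmore flow of a closed connected surface in a complete manifold. Write $B_r(p)$ for open balls in $M$, and $D_r(x)$ for open balls of the induced metric on $\Sigma$, which we call discs. Put

$$\chi(r,t)=\sup_{p\in M}\int_{f_t^{-1}(\overline{B_r(p)})}|A|^2d\mu,\qquad \kappa(r,t)=\sup_{x\in\Sigma}\int_{D_r(x)}|A|^2d\mu\le\chi(r,t).$$

Let $\Lambda=\|\mathrm{Rm}\|_\infty^{1/2}+\mathrm{inj}(M,g)^{-1}$. Let $E_3=8\pi$, and $E_n=4\pi$ for $n\ge4$.

Link assumes that $\Lambda<\infty$ and that five derivatives of $\mathrm{Rm}$ are bounded. For $\varrho$ small in terms of the geometry he obtains, with $c=c(n)>0$,

$$T\ge c\varrho^4\log\frac{c}{\chi(\varrho,0)+\varrho^4\|D\mathrm{Rm}\|_\infty^2\big(\mu_0(\Sigma)+\varrho^2\mathcal W(f_0)\big)}.\tag{0.1}$$

Metzger, Wheeler and Wheeler [MWW] treat $n=3$. They assume in addition that $M$ is simply connected and nonpositively curved, or that the area concentration is small. The euclidean estimate of Palmurella and Rivière [PR] uses balls of the uniformizing metric, with constants depending on the topology, the energy and conformal data. All these results require small concentration. We prove the following.

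**Theorem 0.2** (Lifespan estimate). *Let $n\ge3$ and $0<\delta\le1$. If $\Lambda\varrho\le1$ and $\kappa_0:=\kappa(\varrho,0)\le E_n-\delta$, then*

$$T\ \ge\ c(n,\delta)\,\frac{\varrho^4}{(\kappa_0+\Lambda^2\varrho^2)^2}\,\log\Big(2+\frac{\Lambda^2\varrho^2}{\kappa_0}\Big).$$

*For $\kappa_0=0$ this means $T=\infty$.*

**Theorem 0.3** (The optimal estimate). *Let $n\ge4$. Let $\mathcal T_n(x)$ be the infimum of the lifespans of all closed surfaces in $\mathbb R^n$ with $\chi(1,0)\le x$. Then*

$$\frac{c(n)}{x^2}\Big(\log\frac{8\pi}{4\pi-x}\Big)^{-3}\le\mathcal T_n(x)\le\frac{C(n)}{x^2}\Big(\log\frac{8\pi}{4\pi-x}\Big)^{-3}\qquad\text{for }0<x<4\pi,$$

*and $\mathcal T_n(x)=0$ for $x\ge4\pi$. The upper bounds already hold for immersed spheres in $\mathbb R^4$.*

**Remark.** The bound in Theorem 0.2 is at least $c\varrho^4\log(1+1/\kappa_0)$, so it implies (0.1) with the area term deleted. It also gives $\liminf_{t\nearrow T}\kappa(r,t)\ge E_n$ for every $r>0$ if $T<\infty$. We do not discuss the optimality of $E_3$, or the dependence on $\delta$ in curved manifolds.

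The constants $E_n$ are familiar from the static theory of Müller and Šverák [MS] and Kuwert and Li [KL]. The value $4\pi$ is the total curvature of a complex parabola in $\mathbb C^2$, whose rigidity was studied by Lamm and Nguyen [LN]. Our examples start close to such a parabola. In Blatt's singular examples in $\mathbb R^3$ [Bl], it is not decided whether the singular time is finite.

The first chapter collects facts on single surfaces, including a gap theorem in arbitrary codimension. In the second we prove Theorem 0.2 by applying a local energy identity to individual sheets. The third chapter gives the lower bound near $4\pi$, where the main point is that a bubble cannot move quickly. The fourth contains the examples.

## 1 Foundations

### 1.1 Notation and conventions

We use the notation of [Li] and omit $d\mu$. For any immersion put

$$V=-\big(\Delta H+Q(A^\circ)H+P^\perp\mathrm{Rm}(H,e_i)e_i\big),\qquad \mathcal P=|\nabla A|^2+|A|^4,$$

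where $Q(A^\circ)H=A^\circ_{ij}\langle A^\circ_{ij},H\rangle$. The flow is $\partial_tf=V$. Let $K$ be the Gauss curvature and $K^\pm=\max(\pm K,0)$. The Gauss equation gives

$$\big||A|^2-(|H|^2-2K)\big|\le2\Lambda^2.\tag{1.1}$$

The following facts are in [Li] and need no derivative of $\mathrm{Rm}$.

* If $\Lambda r\le c(n)$, then $B_r(p)$ has harmonic coordinates with $|g_{\alpha\beta}-\delta_{\alpha\beta}|\le C\Lambda r$ and $|\Gamma|\le C\Lambda$. In these coordinates $|A_{\rm eucl}|\le(1+C\Lambda r)|A|+C\Lambda$.
* For such $r$ there is a *cutoff for* $B_r(p)$: a function $\gamma\in C_c^\infty(B_r(p),[0,1])$ with $\gamma=1$ on $B_{r/2}(p)$ and $|D^i\gamma|\le Cr^{-i}$ for $i=1,2$.
* The Michael–Simon inequality $\|u\|_2\le C\int\big(|\nabla u|+(|A|+\Lambda)|u|\big)$ holds for compactly supported $u$.
* Along the flow,
$$\int_0^T\!\!\int|V|^2\le\mathcal W(f_0),\qquad\mu_t(\Sigma)\le\mu_0(\Sigma)+\sqrt{2t}\,\mathcal W(f_0).\tag{1.2}$$

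In Chapters 1 and 2, constants depend only on $n$ and $\delta$. The small constants $c_0$ and $\varepsilon_0$ are fixed by Lemmas 1.1 and 1.3. An immersion is *admissible at scale $r$* if $\kappa(r)\le8\pi-\delta/2$ and $\Lambda r\le c_0$.

### 1.2 Basic facts

Statements close to part (c) of the next lemma appear in [MS, SZ].

**Lemma 1.1.** *Let $f$ be admissible at scale $r$.*

*(a) We have $cs^2\le\mu(D_s(x))\le Cs^2$ for $s\le r$. Moreover $\mu\big(D_{r/2}(x)\cap f^{-1}(B_s(p))\big)\le Cs^2$ for all $p$ and $s$.*

*(b) For $s\le c_1r$, every component of $f^{-1}(B_s(p))$ lies in a disc of radius $Cs\le r/2$.*

*(c) If $\int_{D_r(x)}|A|^2\le\varepsilon_0$, then $d_\Sigma(x,y)\le Cd_M(f(x),f(y))$ for $y\in D_{c_2r}(x)$. If $M=\mathbb R^n$, there is also a conformal chart of radius $cr$ about $x$ with conformal factor between $1/2$ and $2$.*

**Proof.** (a) The upper bound follows from (1.1) and the Fiala–Hartman inequality $\mu(D_s)\le(\pi+\frac12\int_{D_s}K^-)s^2$, see [SST]. From now on we use harmonic coordinates.

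A closed surface in $\mathbb R^n$ has $\int|A|^2\ge8\pi$, so $D_r(x)\ne\Sigma$ if $c_0$ is small. Hence $D_s(x)$ contains $N$ disjoint discs of radius $s/2N$, and on one of them $\int|A|^2\le8\pi/N$. For $N$ large, the Michael–Simon inequality gives $\mu(D_\tau)^{1/2}\le C\frac d{d\tau}\mu(D_\tau)$ for its concentric subdiscs. This proves the lower bound.

For the last assertion we may take $s\le r$ and $p=0$, and compute with euclidean quantities. Let $\zeta$ be a Lipschitz cutoff between $D_{r/2}(x)$ and $D_r(x)$. Since $\operatorname{div}_\Sigma(f/|f|)\ge1/|f|$, the first variation formula gives $\int\zeta/|f|\le Cr$. The field $X=f/\max(|f|,s)^2$ satisfies $\operatorname{div}_\Sigma X\ge|X^\perp|^2+s^{-2}1_{[|f|<s]}$. Testing with $\zeta^2X$ yields

$$s^{-2}\int_{[|f|<s]}\zeta^2\le\frac14\int\zeta^2|H|^2+\frac Cr\int\frac\zeta{|f|}\le C.$$

(b) Suppose that a component contains $x$ and leaves $D_{2Ns}(x)$, where $(2N+1)s\le r/2$. Then $D_{r/2}(x)\cap f^{-1}(B_{2s}(p))$ contains $N$ disjoint discs of radius $s$. By (a), $N\le C$.

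(c) Let $f(x)=0$ and $s=d_\Sigma(x,y)$, and write $o(1)$ for terms that vanish as $\varepsilon_0,c_0\to0$. The component of $f^{-1}(B_{8s})$ containing $x$ has area at most $Cs^2$ and total curvature $o(1)$. We apply Simon's decomposition lemma [Si, Lemma 2.1], which covers immersions after a small perturbation in additional dimensions. For some $\sigma\in(2s,4s)$, the component $U\ni x,y$ of $f^{-1}(B_\sigma)$ is a topological disc. It is a graph of slope $o(1)$ outside sets whose diameters sum to $o(1)s$.

By (a), $\mu(U)\le(\pi+o(1))\sigma^2$. The monotonicity formula [Si] then gives $\mu(U\cap f^{-1}(B_\tau))\le(\pi+o(1))\tau^2$ for $\tau\le\sigma$. Let $10|f(y)|<\tau\le\sigma$. If $x$ and $y$ lay in different components of $f^{-1}(B_\tau)$, monotonicity would bound this area below by $(1.81\pi-o(1))\tau^2$. So they lie in the same component, and $s\le C\tau$ by (b). This gives $s\le C|f(y)|$, which is trivial if $10|f(y)|\ge\sigma$.

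Finally take $s=c_2r/2$. On $U$ there is a solution of $-\Delta v=K$ with $|v|\le C\varepsilon_0$ [MS, Hé]. The metric $e^{-2v}f^*g$ is flat and $U$ is simply connected. Its exponential map at $x$ is the required chart. ∎

**Lemma 1.2.** *Let $\Omega$ be a smooth compact domain in a surface in $\mathbb R^n$. For each boundary curve $\Gamma$ choose a plane $E_\Gamma$. Then*

$$\operatorname{dist}\Big(\int_\Omega(|A|^2-|H|^2),\,4\pi\mathbb Z\Big)\le C\sum_\Gamma\int_\Gamma|T\Sigma-E_\Gamma|\,|A|\,ds.$$

*In particular, the left side is at most $C(\int_{\partial\Omega}|A|\,ds)^2$.*

**Proof.** By Gauss–Bonnet, $\int_\Omega K$ agrees modulo $2\pi$ with the sum of the holonomy angles of the boundary curves. At the cost of a factor $2$, replace $E_\Gamma$ by the nearest tangent plane along $\Gamma$. Transport a unit vector $X$ around $\Gamma$, starting at that point. The total change of $X$ lies in $E_\Gamma$, while $X'=A(\Gamma',X)$ is normal to $\Sigma$. Projecting $X'$ to $E_\Gamma$ and integrating gives the first bound. For the second, use $|T\Sigma-E_\Gamma|\le C\int_\Gamma|A|$. ∎

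**Lemma 1.3.** *Let $0\le\gamma\le1$ be Lipschitz with compact support in $\Sigma$, and let $\int_{[\gamma>0]}|A|^2\le\varepsilon_0$. Then*

$$\int\gamma^2\mathcal P\le C\int\gamma^2(|V||H|+\Lambda^4)+C(\|\nabla\gamma\|_\infty^2+\Lambda^2)\int_{[\gamma>0]}|A|^2.$$

**Proof.** The Codazzi equation gives $\nabla_iA_{jk}=\nabla_jA_{ik}+O(\Lambda^2)$ and $\nabla_iA_{ik}=\nabla_kH+O(\Lambda^2)$. In $\int\gamma^2\langle\nabla_iA_{jk},\nabla_jA_{ik}\rangle$, integrate by parts, commute the derivatives and integrate by parts again. The error terms in the Codazzi equation are never differentiated, and we obtain

$$\int\gamma^2|\nabla A|^2\le C\int\gamma^2(|\nabla H|^2+|A|^4+\Lambda^4)+C\int|\nabla\gamma|^2|A|^2.$$

Testing the definition of $V$ with $\gamma^2H$ gives

$$\int\gamma^2|\nabla H|^2\le C\int\gamma^2\big(|V||H|+(|A|^2+\Lambda^2)|H|^2\big)+C\int|\nabla\gamma|^2|H|^2.\tag{1.3}$$

The Michael–Simon inequality for $\gamma|A|^2$ gives

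$$\int\gamma^2|A|^4\le C\varepsilon_0\int\big(\gamma^2\mathcal P+(|\nabla\gamma|^2+\Lambda^2\gamma^2)|A|^2\big).$$

Combine the three estimates and absorb. ∎

### 1.3 Complete Willmore surfaces

The next proof uses Rivière's conservation law [Ri]. The map $q$ is modelled on the Bäcklund transform of Willmore surfaces in $\mathbb R^4$ [BFLPP].

**Proposition 1.4** (Gap theorem). *If a complete connected Willmore surface in $\mathbb R^n$ satisfies $0<\int|A|^2<8\pi$, then $n\ge4$ and $\int K=-2\pi$.*

**Proof.** The surface is noncompact. By [Hu, Wh, MS] it is proper, has finite topology, and has an integer area density $m\ge1$ at infinity. Moreover $\int K=2\pi(\chi_\Sigma-m)$, where $\chi_\Sigma\le1$ is the Euler characteristic. For orientable surfaces in $\mathbb R^3$ this number lies in $4\pi\mathbb Z$. Since $\int|A|^2=\int|H|^2+4\pi(m-\chi_\Sigma)$, we have $m-\chi_\Sigma\in\{0,1\}$.

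Suppose $n=3$ and $m-\chi_\Sigma=1$. Then $\Sigma$ is nonorientable, so $m=1$. By monotonicity every point has multiplicity at most $m+\frac1{16\pi}\int|H|^2<2$. But a properly embedded surface in $\mathbb R^3$ is orientable.

It remains to exclude $m=\chi_\Sigma=1$. In this case $\Sigma$ is simply connected and $\int K=0$, so $\int|A^\circ|^2=\frac12\int|A|^2<4\pi$. Let $e_1,e_2$ be a positive orthonormal frame, with derivatives $\partial_1,\partial_2$, which is geodesic at the point considered. By the Codazzi equation,

$$S_i=\nabla_iH+\langle H,A^\circ_{ij}\rangle e_j$$

has divergence $\Delta H+Q(A^\circ)H=0$. So there is $L:\Sigma\to\mathbb R^n$ with $\partial_1L=-S_2$ and $\partial_2L=S_1$.

We work in the Clifford algebra of $\mathbb R^n$, with $v^2=-|v|^2$ and its standard scalar product. Put

$$q=L+He_1e_2,\qquad\mathsf D=e_1\partial_1+e_2\partial_2.$$

As $A^\circ$ is symmetric and tracefree, $\mathsf DL=e_2\nabla_1H-e_1\nabla_2H$. Using $\partial_ie_j=A_{ij}$ and $\partial_iH=\nabla_iH-\langle H,A_{ij}\rangle e_j$, we find

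$$\mathsf D(He_1e_2)=\partial_1(He_2)-\partial_2(He_1)+|H|^2e_1e_2=e_1\nabla_2H-e_2\nabla_1H.$$

Thus $\mathsf Dq=0$, that is, $\partial_2q=-e_1e_2\partial_1q$. Multiplication by $e_1e_2$ is orthogonal and skew, so $q$ is weakly conformal. From $0=\mathsf D^2q=-\Delta q+e_iA_{ij}\partial_jq$ we get

$$\Delta q=-2(A^\circ_{11}e_1+A^\circ_{12}e_2)\partial_1q,\qquad\text{hence}\qquad|\Delta q|\le2|A^\circ||\partial_1q|.$$

Lemma 1.3, applied outside a large compact set, gives $\int\mathcal P<\infty$, and therefore $\int|dq|^2<\infty$. Since $\Sigma$ has quadratic area growth, we may integrate by parts against $X\circ q$ for any bounded Lipschitz field $X$. So $q$ defines an integral varifold of finite mass with

$$\int|H_q|^2\le4\int|A^\circ|^2<16\pi.$$

By the monotonicity formula [KS04, Appendix A], a nonzero varifold of this kind has $\int|H_q|^2\ge16\pi$. Hence $q$ is constant, and so is its part $He_1e_2$ of degree three. The area of $\Sigma$ is infinite, so $H=0$. Then $\int|A|^2=-2\int K=0$, a contradiction. ∎

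## 2 Lifespan Theorem

### 2.1 Energy and integral estimates

**Proposition 2.1.** *Let $f$ be admissible at scale $2s$. If $n\ge4$, assume that $\int_{D_{2s}(x)}K^-\le2\pi-\theta$ with $\theta>0$. Then, with $C$ depending also on $\theta$,*

$$\int_{D_s(x)}\mathcal P\le C\int_{D_{2s}(x)}\big(s^2|V|^2+s^{-2}|A|^2+\Lambda^4\big).\tag{2.1}$$

**Proof.** Let $s=1$. Let $r(y)$ be the largest $\tau\le1/4$ with $\int_{D_\tau(y)}|A|^2\le\varepsilon_0$. This function is $1$-Lipschitz. We claim that, for some $N=N(n,\delta,\theta)$,

$$r(y)^{-4}\le N\int_{D_{Nr(y)}(y)}|V|^2\qquad\text{if }y\in D_1(x),\ r(y)\le\frac1{2N}.\tag{2.2}$$

Otherwise take counterexamples $f_j,y_j$ for $N=j$. Let $z_j$ maximize $(jr(y_j)-d_\Sigma(y_j,z))/r(z)$. Then $r(z_j)\le r(y_j)$. The disc of radius $jr(z_j)/2$ about $z_j$ lies in $D_{jr(y_j)}(y_j)$, and $r\ge r(z_j)/2$ on it.

Rescale so that $r(z_j)=1$. Now $\Lambda\to0$. On discs of any fixed radius about $z_j$ we have $\int|V|^2\to0$, and $\int\mathcal P$ is bounded by Lemma 1.3. Local $L^4$ bounds on $A$ give graph representations of uniform size and subconvergence in $C^1$ [La, Br]. In these graphs $A$ is bounded in $W^{1,2}$, so it converges strongly in every $L^p$, $p<\infty$.

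The pointed limit is a complete connected weak solution of the Willmore equation in $\mathbb R^n$, of class $W^{3,2}_{\rm loc}$. It is smooth by elliptic regularity. It satisfies $\varepsilon_0\le\int|A|^2<8\pi$, and $\int K^-<2\pi$ if $n\ge4$. This contradicts Proposition 1.4 and proves (2.2).

Cover $D_1(x)$ by discs $D_{r_i/4}(y_i)$, with $y_i\in D_1(x)$ and $r_i=r(y_i)$, such that the discs $D_{r_i/20}(y_i)$ are disjoint. By Lemma 1.1(a), the discs $D_{r_i/2}(y_i)$ have bounded overlap. Summing Lemma 1.3 gives (2.1), up to the additional term $C\sum r_i^{-2}$ over those $i$ with $r_i\le1/2N$. By (2.2), this term is at most $C\sum r_i^2\int_{D_{Nr_i}(y_i)}|V|^2$. For each dyadic size of $r_i$ these discs have overlap at most $CN^2$, and the factor $r_i^2$ makes the sum over the sizes converge. ∎

**Lemma 2.2.** *If $\kappa(4s)\le\varepsilon_0$ and $4\Lambda s\le c_0$, then*

$$\int_{D_s(x)}(|\nabla H|^2+|H|^4)\le C\int_{D_{4s}(x)}(s^2|V|^2+s^{-2}|H|^2).$$

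**Proof.** Let $s=1$, let $\gamma$ be a cutoff between $D_1$ and $D_2$, and let $\|\cdot\|$ be the norm of $L^2(D_4)$. The Michael–Simon inequality and Lemma 1.3 give

$$\|\gamma H\|_4^2\le C\|H\|\big(\|\gamma\nabla H\|+\|H\|\big),\qquad\|A\|_{L^4(D_2)}^4\le C(1+\|V\|\|H\|).$$

Inserting these in (1.3) yields $\|\gamma\nabla H\|^2\le C(\|V\|\|H\|+\|H\|^2)$. Both bounds follow. ∎

Let $\tilde\eta:M\times I\to[0,1]$ be smooth, where $I$ is a time interval. Let $Z$ be either $\Sigma\times I$, or a component of $f^{-1}(B)\cap(\Sigma\times I)$ for a ball $B$ in which $\tilde\eta$ is compactly supported. Write $Z_t$ for its time slices, and put $\eta=\tilde\eta(f,t)$. The following integrals are over $Z_t$.

The variation formulas for $H$ and $d\mu$, and the variation of $K\,d\mu$ under the change $-2\langle A,V\rangle$ of the metric, give the identities (compare [Ru])

$$\begin{aligned}\frac d{dt}\int\eta|H|^2+2\int\eta|V|^2&=\int\dot\eta|H|^2+2\int\langle V,2\nabla_{\nabla\eta}H+(\Delta\eta)H\rangle,\\ \frac d{dt}\int\eta K&=\int\dot\eta K-\int\langle V,A_{ij}-\delta_{ij}H\rangle\nabla^2_{ij}\eta.\end{aligned}$$

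Here $\dot\eta=\tilde\eta_t+D\tilde\eta\cdot V$ and $\nabla^2\eta=D^2\tilde\eta+D\tilde\eta\cdot A$. Hence

$$\Big|\frac d{dt}\int\eta|H|^2+2X-\int\tilde\eta_t|H|^2\Big|+\Big|\frac d{dt}\int\eta K-\int\tilde\eta_tK\Big|\le CJ,\tag{2.3}$$

where

$$X=\int\eta|V|^2,\qquad J=\int|V|\Big(|D\tilde\eta|(|\nabla H|+|A|^2+\Lambda^2)+|D^2\tilde\eta||A|\Big).$$

For the first term in (2.3), one may replace $A$ by $H$ and omit $\Lambda$ in $J$.

**Lemma 2.3.** *Suppose that $D\tilde\eta$ and $D^2\tilde\eta$ vanish outside an open set $O$, contained in $B$ if $Z$ is a component. Let $\omega,s$ be positive functions on $O$ such that*

* *$\omega\le4\tilde\eta$, and $|D^i\tilde\eta|\le\omega s^{-i}$ for $i=1,2$;*
* *each ball $B_{s(p)}(p)$ lies in $O$, and $\omega$ and $s$ vary on it by a bounded factor;*
* *the hypotheses of Proposition 2.1 hold on the discs $D_{s(f(x))}(x)$, $x\in Z_t\cap f_t^{-1}(O)$.*

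*Then for every $\varepsilon>0$*

$$J\le\varepsilon X+C_\varepsilon\sqrt{XF},\qquad F=\int_{Z_t\cap f_t^{-1}(O)}\omega s^{-4}(|A|^2+\Lambda^2).\tag{2.4}$$

**Proof.** By Cauchy–Schwarz, $J^2\le CX(\int\omega s^{-2}\mathcal P+F)$. Apply (2.1) on $D_{\tau s}(x)$, multiply by $\omega s^{-2}(\tau s)^{-2}$, and integrate in $x$. By Fubini and Lemma 1.1(a), $\int\omega s^{-2}\mathcal P\le C\tau^2X+C\tau^{-2}F$. Now take $\tau$ small. ∎

If $\gamma$ is a cutoff for $B_r(p)$, we may take $\tilde\eta=\omega=\gamma^4$ and $s=cr\gamma$. Whenever the third hypothesis holds, we obtain

$$\frac d{dt}\int_{Z_t}\gamma^4(|H|^2-2K)+\int_{Z_t}\gamma^4|V|^2\le Cr^{-4}\int_{Z_t}(|A|^2+\Lambda^2).\tag{2.5}$$

If $\kappa(r,t)\le\varepsilon_0$ and $\Lambda r\le c_0$, the same argument with Lemma 2.2 in place of (2.1) gives

$$\frac d{dt}\int_{Z_t}\gamma^4|H|^2+\int_{Z_t}\gamma^4|V|^2\le Cr^{-4}\int_{Z_t}|H|^2.\tag{2.6}$$

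### 2.2 Following the sheets

Arbitrarily many sheets may pass through a ball. To remove the area from the estimates, we must show that they do not merge quickly. Call a compact interval $I\subset[0,T)$ *$\sigma$-tame* if the following holds for every $t\in I$.

**(T1)** Each $z\in\Sigma\times I$ is joined to $\Sigma\times\{t\}$ by a path in $\Sigma\times I$ that $f$ maps into $B_\sigma(f(z))$.

**(T2)** If two points of $\Sigma\times\{t\}$ are joined by a path in $\Sigma\times I$ mapped into $B_r(p)$, then they are joined by a path in $\Sigma\times\{t\}$ mapped into $B_{r+\sigma}(p)$.

The union of two adjacent intervals that are $\sigma_1$- and $\sigma_2$-tame is $(\sigma_1+\sigma_2)$-tame. For (T2), first replace each excursion into the other interval by a path in the common time slice. Also, by continuity, $[0,t]$ is $\sigma$-tame for any given $\sigma$ if $t$ is small enough.

**Lemma 2.4.** *Let $\Lambda r\le c_0$ and $\kappa(r,\cdot)\le\varepsilon_0$ on $I$, and put $s=c_3r$. Then each time slice of a component $Z$ of $f^{-1}(B_s(p))\cap(\Sigma\times I)$ has intrinsic diameter at most $Cs\le r/4$. If $|I|\le cr^4$, then $I$ is $r$-tame.*

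**Proof.** By Lemma 1.1(c), two points of $f_t^{-1}(B_s(p))$ have intrinsic distance either at most $Cs$ or at least $c_2r>10Cs$. The first alternative is therefore an equivalence relation, and for two fixed points it is locally constant in $t$. The quotient of $Z$ by this relation is a connected Hausdorff space on which $t$ is a local homeomorphism to $I$. Such a map is injective. This proves the first assertion.

For $z=(x,t_0)$, let $Z(z)$ be the component of $f^{-1}(B_{s/2}(f(z)))\cap(\Sigma\times I)$ containing $z$. Let $\gamma$ be a cutoff for this ball, and put $a(t)=\int_{Z(z)_t}\gamma^4$. Then $a(t_0)\ge cs^2$ and $|a'|\le C\sqrt X$. By (2.5), $\int_IX\,dt\le C$. Hence $a>0$ on $I$ if $|I|\le cr^4$, which proves (T1).

For nearby points $z,z'$, the sets $Z(z)$ and $Z(z')$ lie in one component of $f^{-1}(B_s(f(z)))\cap(\Sigma\times I)$. Their slices at time $t$ are nonempty, and so are joined by a geodesic of length at most $r/4$. Chaining such geodesics along a path proves (T2). ∎

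### 2.3 Estimating the lifespan

**Proposition 2.5.** *Under the assumptions of Theorem 0.2, $T>c\varrho^4$.*

**Proof.** After decreasing $\varrho$ by a fixed factor and scaling, we may assume that $\varrho=1$ and that $\Lambda$ is as small as required below. Put $R=c_1/2$. We shall choose a small number $a$, and then a small time $t_*$. Constants $C$ do not depend on $a$.

Suppose that $T\le t_*$, and consider the conditions

$$\kappa(R/2,t)\le E_n-\delta/2,\qquad\kappa(at^{1/4},t)\le\varepsilon_0.\tag{2.7}$$

They hold for small $t$. Assume that they hold on $[0,t_1]$. We show that both are strict at $t_1$. By (1.1), Proposition 2.1 applies with $\theta=\delta/8$ at scales up to $R/2$.

*Step 1: the size of a component.* By Lemma 2.4, each interval $[\tau/2,\tau]\subset[0,t_1]$ splits into $Ca^{-4}$ intervals that are $a\tau^{1/4}$-tame. Summing over $\tau=2^{-k}t_1$, we see that $[0,t_1]$ is $\sigma$-tame with $\sigma=Ca^{-3}t_1^{1/4}$. Put $R'=c_1R/4$, and take $t_*$ so small that $2\sigma\le R'$.

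Let $Z$ be a component of $f^{-1}(B_R(p))$ in $\Sigma\times[0,t_1]$. Let $Z'\supset Z$ be the corresponding component for $B_{R+\sigma}(p)$. By (T2) and Lemma 1.1(b), $Z'_0$ lies in one disc of radius $1/2$. It is therefore covered by $C$ discs $D_{R'}(x_i)$ of the initial metric.

By (T1), every point of $Z_t$ is joined to some $(x_i,0)$ within $f^{-1}(B_{R'+\sigma}(f_0(x_i)))$. By (T2), the points belonging to a given $i$ lie in one component of $f_t^{-1}(B_{2R'}(f_0(x_i)))$. Lemma 1.1(b) at time $t$ now shows that $Z_t$ is covered by $C$ discs of radius $R/4$. Consequently

$$\int_{Z_t}(1+|A|^2)\le C,\qquad\mu\big(Z_t\cap f_t^{-1}(B_s(p))\big)\le Cs^2\quad\text{for all }s.\tag{2.8}$$

*Step 2: the first condition.* Let $\gamma$ be a cutoff for $B_R(p)$. By (1.1), (2.5) and (2.8),

$$\int_{Z_{t_1}}\gamma^4|A|^2+\int_0^{t_1}\!\!\int_{Z_t}\gamma^4|V|^2\le E_n-\delta+C(t_1+\Lambda^2).\tag{2.9}$$

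Every disc of radius $R/2$ at time $t_1$ lies in some $Z_{t_1}\cap[\gamma=1]$. So the first inequality in (2.7) is strict.

*Step 3: the second condition.* Suppose that equality holds at $t_1$, for a disc centred at $x$. Take $p=f(x,t_1)$ and $Z\ni(x,t_1)$. For $a^4t_1\le\tau\le t_1$ put $r=b\tau^{1/4}$, where $b\ge2$ is a large constant. At time $t=t_1-\tau$, (2.5) and (2.8) give

$$\int_{Z_t\cap f_t^{-1}(B_r(p))}|A|^2\ge\varepsilon_0-Cb^{-4}-C\Lambda^2\ge\varepsilon_0/2.$$

Let $s=b'r$. Use Cauchy–Schwarz and (2.8), and sum (2.1) over a maximal $s$-separated subset of this domain. We get

$$cr^{-2}\le\int_{Z_t\cap f_t^{-1}(B_r(p))}|A|^4\le Cs^2\int_{Z_t\cap f_t^{-1}(B_{3s}(p))}|V|^2+Cs^{-2}.\tag{2.10}$$

For a large constant $b'$ the last term is absorbed, and for small $t_*$ we have $3s\le R/2$. Thus $\int_{Z_t}\gamma^4|V|^2\ge c/\tau$. Integrating in $\tau$ and using (2.9) gives $\log(1/a)\le C$, which is false for small $a$.

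*Step 4: conclusion.* We have shown that (2.7) holds on $[0,T)$. By (T1) the flow stays in a compact set. A neighbourhood of this set embeds isometrically in a closed $n$-manifold, so (0.1) is available. We use it only qualitatively, and constants may now depend on the flow.

The area is bounded by (1.2). Applying (0.1) at time $t$ with $\varrho=(T-t)^{1/4}$ gives $\chi((T-t)^{1/4},t)\ge c$ for $t$ near $T$. By the area bound and Lemma 1.1(a), (2.8) holds with $\Sigma$ in place of $Z_t$. As in (2.10), we find $\int|V|^2\ge c/(T-t)$. This contradicts (1.2). ∎

**Proof of Theorem 0.2.** We may assume $\kappa_0>0$. Put $y=\kappa_0+\Lambda^2\varrho^2$ and $r=c_4\varrho y^{-1/2}$ with $c_4$ small, so that $\Lambda r\le c_4$. We claim that

$$h:=\kappa(r,0)\le\min(E_n-\delta,\ C\kappa_0/y).$$

This is clear if $r\le\varrho$. Otherwise $\kappa_0\le c_4^2$. As long as $\varrho\le r'\le r$ and $\kappa(r',0)\le1$, Lemma 1.1(a) lets us cover any disc of radius $r'$ by $C(r'/\varrho)^2$ discs of radius $\varrho$. Hence $\kappa(r',0)\le Cc_4^2\kappa_0/y<1$, and the claim follows by continuity.

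Proposition 2.5 gives $T>cr^4$. It remains to show that $T\ge cr^4\log(1/h)$ for small $h$. Let $r=1$, and suppose that $\kappa(1,\cdot)\le\varepsilon_0$ on $[0,t]$. Apply (2.6) to the components in Lemma 2.4. A covering argument and Gronwall's lemma give

$$\sup_x\int_{D_1(x)}|H|^2\,\Big|_t+\int_0^tX\le Che^{Ct}$$

for each such component. By (2.3) and (2.4),

$$\Big|\frac d{dt}\int_{Z_t}\gamma^4(|H|^2-2K)\Big|\le C(X+\sqrt X).$$

Therefore $\kappa(1,t)\le C(\sqrt h\,e^{Ct}+c_4^2)$. This is less than $\varepsilon_0$ for $t\le c\log(1/h)$. By Proposition 2.5 the flow cannot stop before that time. ∎

## 3 The lifespan near the threshold

In this chapter $M=\mathbb R^n$ with $n\ge4$. The concentration is at most $4\pi$, so the constants of Lemma 1.1 depend only on $n$. Write

$$\nu(\Omega)=\int_{f^{-1}(\Omega)}|A|^2,\qquad\mathcal D(\Omega)=4\pi-\nu(\Omega).$$

We shall use

$$|A|^2\ge2K^-+\tfrac12|H|^2,\qquad K^+\le\tfrac14|H|^2.\tag{3.1}$$

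For $0<\theta<1/10$, call $q\in\mathbb R^n$ a *$\theta$-bubble point* if $\int_{f^{-1}(B_\theta(q))}K^->2\pi-\theta$.

### 3.1 Transport of curvature

Let $\Omega$ be a ball or a spherical shell, with radii and thickness at least $1$. Let $d$ be the signed distance from $\partial\Omega$, negative inside, and put $\Omega^\pm=[d<\pm\theta]$.

**Lemma 3.1.** *Suppose that during $[0,t]$ we have $\chi(1,\cdot)\le4\pi$, and that the collar $[|d|<\theta]$ has $\nu$-measure at most $C(n)$ and contains no $\theta$-bubble point. Then*

$$\nu_t(\Omega^-)\le\nu_0(\Omega^+)+C_\theta\exp(-c_\theta t^{-1/3}).\tag{3.2}$$

*Moreover, for a time-independent $\tilde\eta$ with $1_{\Omega^-}\le\tilde\eta\le1_{\Omega^+}$,*

$$\Big|\int\eta K\,\Big|_t-\int\eta K\,\Big|_0\Big|\le\nu_0(\Omega^+)-\nu_t(\Omega^-)+C_\theta t.\tag{3.3}$$

**Proof.** Let $k\ge4$ and $0\le v\le1/t$. At time $\tau\le t$ put

$$y=2d/\theta+v\tau,\qquad\tilde\eta=a_k\int_y^\infty(1-z^2)_+^k\,dz,$$

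where $a_k\le Ck$ makes $\tilde\eta=1$ for $y\le-1$. Lemma 2.3 applies, uniformly in $k$, with

$$O=[|y|<1],\qquad\omega=a_k(1-y^2)^{k+1}/k,\qquad s=c\theta(1-y^2)/k.$$

Here $\omega\le4\tilde\eta$ follows from $\int_y^1(1-z^2)^k\,dz\ge\int_y^1z(1-z^2)^k\,dz$. Together with (2.3) this gives

$$\frac d{d\tau}\int\eta|A|^2+X\le a_k\int_O\big(C_\theta k^3(1-y^2)^{k-3}-v(1-y^2)^k\big)\,d\nu.$$

Choose $v=8C_\theta k^3$ and $k=\lfloor(8C_\theta t)^{-1/3}\rfloor$. The integrand is nonpositive where $1-y^2\ge1/2$, so the right side is at most $C_\theta k^42^{-k}$. This proves (3.2) for small $t$.

The choice $k=4$, $v=0$ gives $\int_0^tX\le\nu_0(\Omega^+)-\nu_t(\Omega^-)+C_\theta t$. It also gives $|\frac d{d\tau}\int\eta K|\le X+C_\theta$, by (2.3) and (2.4). This proves (3.3). Estimate (3.2) is asserted, and will be used, only for $t\le1$, where this second choice covers the remaining values of $t$. ∎

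### 3.2 The tail of a bubble

Lemma 3.1 is useful only while bubbles keep away from the collar. We shall locate a bubble by the small curvature that it leaves at a distance. The renormalization of the Gauss map below is an analogue of the Möbius normalizations used for the rigidity of maps of degree one [BMS, To].

**Proposition 3.2.** *Let $f_j$ be closed surfaces with $\chi_{f_j}(R_j)<4\pi$, where $R_j\to\infty$, and suppose that $\int_{f_j^{-1}(B_{10})}K^-\to2\pi$. Fix $r_0\ge20$ and put $d_j=\mathcal D_j(B_{r_0})>0$. After passing to a subsequence, there are a point $p_0\in\overline{B_{10}}$ and a plane $E\ni p_0$ with the following properties.*

*(i) $\nu_j\to4\pi\delta_{p_0}$ as Radon measures, and $\mathcal D_j(B_{1/2}(p_0))=O(d_j)$.*

*(ii) Let $E'\subset E$ be an open half-plane with $p_0$ on its boundary, and let $N<\infty$. There is a compact set in $E'\cap B_1(p_0)$ all of whose neighbourhoods $O\subset\mathbb R^n$ satisfy $\liminf_j\nu_j(O)/d_j\ge N$.*

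**Proof.** By (3.1), $\nu_j(B_{10})\to4\pi$ and $\int_{f_j^{-1}(B_{R_j})}|H|^2\to0$. In particular $d_j\to0$.

*Step 1: hole filling.* Fix $r\ge r_0$. For large $j$, each component $U$ of $f_j^{-1}(B_{2r})$ meeting $f_j^{-1}(B_r)$ has area at most $Cr^2$. By the coarea formula, some $\sigma\in(r,2r)$ gives a smooth domain $\Omega_U=U\cap[|f_j|\le\sigma]$ with

$$\Big(\int_{\partial\Omega_U}|A|\Big)^2\le C\int_{U\cap[|f_j|\ge r]}|A|^2.\tag{3.4}$$

By Lemma 1.2, $\int_{\Omega_U}(|A|^2-|H|^2)$ equals $4\pi k_U$, with $k_U\in\mathbb Z$, up to an error of this size. The sum of the errors tends to zero. Hence $k_U=1$ for exactly one component $U_j(r)$, and $k_U=0$ for the others. Summing gives

$$\mathcal D_j(B_{2r})+\int_{f_j^{-1}(B_r)}|H|^2\le C\big(\mathcal D_j(B_r)-\mathcal D_j(B_{2r})\big),$$

with $C$ independent of $r$. Thus $\mathcal D_j(B_{2^kr_0})\le(\frac C{C+1})^kd_j$ for every fixed $k$ and large $j$. Since $k$ is arbitrary,

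$$\int_{f_j^{-1}(B_r)}|H|^2=o(d_j)\qquad\text{for every fixed }r.\tag{3.5}$$

The components other than $U_j(r)$ together contribute $O(d_j)$ to $\nu_j(B_r)$.

*Step 2: the limit surface.* The sets $U_j(r)$ increase with $r$, and have bounded area ratios by Lemma 1.1. Let $\nu_j\to\nu$, and let $S$ be the finite set of atoms of $\nu$ of mass at least $\varepsilon_0$. Away from $S$ we use the charts of Lemma 1.1(c). Their transition maps are conformal, and so subconverge. In each chart $\Delta f_j\to0$ in $L^2$, so $f_j$ subconverges strongly in $W^{2,2}_{\rm loc}$.

Letting $r\to\infty$ by a diagonal argument, we obtain a proper minimal surface $\Sigma_\infty$ in $\mathbb R^n\setminus S$ with bounded area ratios. Each component is a stationary varifold in $\mathbb R^n$, and hence unbounded. It has $A=0$ outside $\overline{B_{10}}$, and so everywhere by analyticity. Therefore $\nu$ is supported in $S$.

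Lemma 1.2, applied as in Step 1 on small balls, shows that each atom lies in $4\pi\mathbb Z$. Thus $\nu=4\pi\delta_{p_0}$. The surface $\Sigma_\infty$ has finitely many components. Each is a plane, or a finite cover $z\mapsto p_0+z^m$, $z\in\mathbb C\setminus\{0\}$, of a plane punctured at $p_0$.

*Step 3: renormalizing the Gauss map.* Fix an oriented component $\Sigma'$ of $\Sigma_\infty$. On the orientation cover of the $j$-th surface, consider the Gauss map $G_j=[e_1-ie_2]\in\mathbb{CP}^{n-1}$. It satisfies $c|A|\le|dG_j|\le C|A|$ and $|\bar\partial G_j|\le C|H|$.

On a coordinate disc of $\Sigma'$ outside $\overline{B_{r_0}}$, the energy of $G_j$ is $O(d_j)$. By Poincaré's inequality, after a unitary change of coordinates, $G_j$ is within $O(\sqrt{d_j})$ of $o=[1:0]$ in $L^2$ on this disc. Put

$$\tilde G_j=\Psi_j\circ G_j,\qquad\Psi_j[z_0:z']=[z_0:d_j^{-1/2}z'].$$

The map $\Psi_j$ is holomorphic, homotopic to the identity, and $d_j^{-1/2}$-Lipschitz. By (3.5), $\bar\partial\tilde G_j\to0$ in $L^2(U_j(r))$.

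By (3.4), we can fill the boundary curves of $G_j$ on the cover of $\Omega_{U_j(r)}$ with discs of total area $O(d_j)$. The resulting cycle has bounded pairing with the Fubini–Study form, and $\Psi_j$ preserves this pairing. The images of the filling discs under $\Psi_j$ have bounded area. The Dirichlet energy of a map is the integral of the pulled back form plus a multiple of $\int|\bar\partial\,\cdot\,|^2$. Hence $\tilde G_j$ has bounded energy on the cover of $\Omega_{U_j(r)}$.

A subsequence converges weakly in $W^{1,2}_{\rm loc}(\Sigma')$ to a weak solution $\tilde G$ of $\bar\partial\tilde G=0$. Such a map from a Riemann surface to $\mathbb{CP}^{n-1}$ is holomorphic [UY]. It has finite energy near the puncture, if there is one, and so extends holomorphically across it. By the choice of $o$, its image is not contained in $[z_0=0]$. Thus $\tilde G=[1:g]$ with $g$ meromorphic.

Around any point of $\Sigma'$, Fubini's theorem provides a small circle, avoiding the poles of $g$, on which a subsequence of $\tilde G_j$ is bounded in $W^{1,2}$ and converges uniformly. On this circle $\int|A|\,ds=O(\sqrt{d_j})$. Apply Lemma 1.2 and (3.5) to the enclosed disc. The integer is zero by Step 2, so the disc carries total curvature $O(d_j)$.

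Finitely many such discs cover the part of $\Sigma_\infty$ in $\overline{B_{r_0}}\setminus B_{1/4}(p_0)$. With Step 1, this proves (i).

*Step 4: the limit has a pole.* Embed $\mathbb{CP}^{n-1}$ in a euclidean space. The maps $(G_j-o)/\sqrt{d_j}$ converge almost everywhere to $g$, regarded as a map into $T_o\mathbb{CP}^{n-1}$. By Step 3 they converge weakly in $W^{1,2}_{\rm loc}(\Sigma')$ and strongly in $L^2_{\rm loc}(\Sigma')$. So $g$ has no poles in $\Sigma'$.

Since $\nu_j(B_{R_j}\setminus B_{r_0})\le d_j$, the function $g$ has finite Dirichlet integral near infinity. Hence $g$ is constant if $\Sigma'$ is a plane, and a polynomial in $1/z$ otherwise.

Suppose that $g$ is constant for every component. Then on each sheet of $U_j(r_0)$ over $1<|x-p_0|<2$, the tangent planes are within $o(\sqrt{d_j})$ of a fixed plane in $L^2$, while $\|A\|_2=O(\sqrt{d_j})$. The first bound of Lemma 1.2 and the coarea formula give $\nu_j(B_2(p_0))\ge4\pi-o(d_j)$. This contradicts the definition of $d_j$.

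So on some component $g$ has a pole at the puncture. Let $E$ be the plane covered by this component. The Dirichlet integral of $g$ is infinite in every sector at the puncture, and (ii) follows by lower semicontinuity. ∎

### 3.3 Estimating the lifespan

**Proof of the lower bound in Theorem 0.3.** For $x\le4\pi-1/2$, use Theorem 0.2. If the bound fails in the remaining range, then after scaling there are flows $f_j$ and numbers $0<\delta_j\le1/2$ with

$$\chi(\varrho_j,0)\le4\pi-\delta_j,\qquad\varrho_j\to\infty,\qquad T_j|\log\delta_j|^3\to0.$$

Choose $\theta_j\to0$ so slowly that $C_{\theta_j}T_j\to0$ and the error in (3.2) is at most $\delta_j/4$ for $t<T_j$. We omit the index $j$ from $\nu_t$ and $\mathcal D_t$.

Let $P_j$ be a maximal $1$-separated subset of $\{p:\nu_0(B_{1/4}(p))>2\pi\}$. By the concentration bound, distinct points of $P_j$ are at least $3\varrho_j/2$ apart. Put $N_j=\bigcup_{p\in P_j}B_1(p)$. Let $t_j$ be the supremum of the times up to which

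$$\chi(\varrho_j/4,\cdot)\le4\pi-\delta_j/2\quad\text{and all }\theta_j\text{-bubble points lie in }N_j.$$

Both conditions hold initially.

About any point $p$ there is a sphere of radius between $\varrho_j/3$ and $\varrho_j/2$ whose collar misses $N_j$. So (3.2) gives $\nu_t(B_{\varrho_j/4+1}(p))\le4\pi-3\delta_j/4$ up to time $t_j$, and the first condition cannot be the first to fail. By Theorem 0.2, it cannot hold up to $T_j$ either. Hence $t_j<T_j$, and at time $t_j$ there is a point $q_j\notin N_j$ with

$$\int_{f^{-1}(\overline{B_{\theta_j}(q_j)})}K^-\ge2\pi-\theta_j.$$

Translate $q_j$ to the origin. The collar of $B_2$ or of $B_6$ misses $N_j$. For this ball, (3.1) and (3.3) show that $\int_{f^{-1}(B_{10})}K^-\to2\pi$ also at time $0$.

Apply Proposition 3.2 at time $0$ with $r_0=21$, and let $p_0$ be the concentration point. There are $p_j\in P_j$ converging, along a subsequence, to a point $p$ with $|p-p_0|\le1/4$. Since $0\notin N_j$, we have $1\le|p|\le11$.

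Estimate (3.2), applied to a ball, gives

$$\mathcal D_{t_j}(B_{20})\ge\mathcal D_0(B_{21})-\delta_j/4\ge\tfrac12\mathcal D_0(B_{21}).$$

Apply it also to the shell with $\Omega_j^+=B_{15}(p_j)\setminus\overline{B_1(p_j)}$. This shell is disjoint from $B_{1/2}(p_0)$, and the two sets together initially carry at most $4\pi-\delta_j$. By Proposition 3.2(i),

$$\nu_{t_j}(\Omega_j^-)\le\nu_0(\Omega_j^+)+\delta_j/4\le\mathcal D_0(B_{1/2}(p_0))=O\big(\mathcal D_{t_j}(B_{20})\big).\tag{3.6}$$

Now apply Proposition 3.2 at time $t_j$ with $r_0=20$. The concentration point is the origin, which does not lie in $B_1(p)$. So the plane $E$ contains an open half-plane $E'$, with $0$ on its boundary, that misses $\overline{B_1(p)}$. Every compact subset of $E'\cap B_1$ has a neighbourhood contained in $\Omega_j^-$ for large $j$. Thus (ii) contradicts (3.6). ∎

## 4 Singularities in finite time

We use a symmetry reduction, as Chang, Ding and Ye [CDY] did for the harmonic map flow. Near a doubly covered plane, the Willmore flow will be governed by $u_t+u_{rrrr}=0$. Smoothness of the surface forces an approximate sign on $u$ near $r=0$, and this equation does not preserve signs.

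### 4.1 Equivariant spheres

Consider immersed spheres in $\mathbb C^2$ of the form

$$f(s,\vartheta)=\big(a(s)e^{2i\vartheta},\,b(s)e^{i\vartheta}\big),\qquad a,b\text{ real}.$$

These are the immersions that are equivariant under the indicated circle action and complex conjugation. By uniqueness, the flow preserves this class. Both poles are mapped to $0$, with tangent plane $\{0\}\times\mathbb C$.

Let $s$ be arclength from the first pole, and write

$$(a',b')=(\cos\phi,\sin\phi),\qquad(2a,b)=\ell(\cos\alpha,\sin\alpha),\qquad\beta=\phi-\alpha,\qquad\psi=\phi+\alpha.$$

We may assume $\alpha=\phi=\pi/2$ at this pole. The metric is $ds^2+\ell^2d\vartheta^2$. Put

$$p=\tfrac32\cos\beta+\tfrac12\cos\psi,\qquad m=\tfrac32\cos\beta-\tfrac12\cos\psi.$$

Then $\ell'=p$ and $\ell\alpha'=\frac32\sin\beta-\frac12\sin\psi$. At $\vartheta=0$, take the normals $N_1=(-\sin\phi,\cos\phi)$ and $N_2=i(-\sin\alpha,\cos\alpha)$. Differentiation gives, in the frame $\partial_s,\ell^{-1}\partial_\vartheta$,

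$$A_{11}=\phi'N_1,\quad A_{12}=\alpha'N_2,\quad A_{22}=\frac{3\sin\beta+\sin\psi}{2\ell}N_1,\quad\nabla_sN_1=0,\quad\nabla_\vartheta N_1=mN_2.$$

Write $H=hN_1$, $V=vN_1$ and $\partial_\sigma=\ell\partial_s$. We obtain

$$\alpha_\sigma=\tfrac32\sin\beta-\tfrac12\sin\psi,\qquad\beta_\sigma+3\sin\beta=\ell h,\qquad-h_{\sigma\sigma}+Uh=\ell^2v,\tag{4.1}$$

where

$$U=m^2-\tfrac12(\ell h-3\sin\beta-\sin\psi)^2.$$

For $\beta=h=0$ this potential equals $1+\frac34(1-\cos\psi)^2$. Hence for small $|\beta|$, and for every value of $\alpha$,

$$U\ge\tfrac12-C\ell^2h^2,\qquad|U-1|\le C(\alpha^2+\beta^2+\ell^2h^2),\qquad|p-2|\le C(\alpha^2+\beta^2).\tag{4.2}$$

Put $r=\ell/2$, so that $r\le|f|\le2r$. The parabola $z_2^2=4\lambda^2z_1$ has $\beta=0$ and $\alpha=\alpha_\lambda(r)$, where $\sin\alpha_\lambda\tan\alpha_\lambda=\lambda^2/r$. In particular $0<\alpha_\lambda\le\lambda r^{-1/2}$. Since $K=-\ell''/\ell$, it satisfies

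$$\int_{[r\le r_1]}|A|^2=4\pi\cos^2\alpha_\lambda(r_1).\tag{4.3}$$

**The initial surfaces.** Let $0<\lambda\le\varepsilon$ be small. Let $\varphi\in C_c^\infty(1,\infty)$ satisfy $\|\varphi\|_{W^{2,2}}\le1$, and let $R\ge\varepsilon^{-2}$ be so large that $\operatorname{spt}\varphi\subset(1,R/16)$. Prescribe

$$\alpha(r,0)=\alpha_\lambda(r)+\varepsilon r^{-3/2}\varphi(r)\qquad\text{for }r\le R,$$

and cut $\alpha$ off to zero on $[R,2R]$. Continue the profile by the $R$-fold dilate of a fixed curve, which stays outside the unit disc until it returns to the origin along the $b$-axis. This defines a smooth immersed sphere.

For $1\le r\le2R$ on the first arc, $|A|\le C(r|\alpha_{rr}|+|\alpha_r|+|\alpha|/r)$. So this part has total curvature at most $C\varepsilon^2$. Hence $\int|A|^2\le C$ on the whole sphere, and $\int_{f_0^{-1}(B_R)}|H|^2\le C\varepsilon^2$. All constants in this chapter are absolute.

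### 4.2 Comparison with the linear equation

Assume in this section that $T>1$. All statements refer to $0\le t\le1$. Write $\mathsf D=r\partial_r$, and let $\langle\cdot,\cdot\rangle$ and $\|\cdot\|$ refer to $L^2((0,R/8),dr/r)$.

**Lemma 4.1.** *The arc issuing from the first pole is a graph $\alpha=\alpha(r,t)$ over $0\le r\le R/4$. On it,*

$$|\beta|+\|\beta\|+\|\mathsf D\beta\|+\|rh\|\le C\varepsilon,\qquad\alpha\ge-C\varepsilon,\qquad\alpha^2\le C\min\big(1,\varepsilon^2(1+1/r)\big).$$

*Moreover $Y=\|h\|+\|\mathsf Dh\|$ satisfies $\int_0^1Y^2dt\le C\varepsilon^2$.*

**Proof.** By Gauss–Bonnet and (1.2), $\int|A|^2$ and $\int_0^1\!\int|V|^2$ are bounded. A ball of radius $\tau R$ centred in $B_R\setminus B_{R/2}$ has $c/\tau$ disjoint images under the circle action. For a small fixed $\tau$ it therefore carries curvature at most $\varepsilon_0$. By Lemma 1.3, the integral of $\mathcal P$ over this shell is at most $C(\|V\|_2+R^{-2})$.

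For a cutoff for $B_R$ we thus have $J\le C(R^{-1}\|V\|_2^{3/2}+R^{-2}\|V\|_2)$ in (2.3). It follows that

$$\sup_t\int_{f_t^{-1}(B_{R/2})}|H|^2+\int_0^1\!\!\int_{f_t^{-1}(B_{R/2})}|V|^2\le C\varepsilon^2+C/R\le C\varepsilon^2.\tag{4.4}$$

Until the arc leaves $B_{R/2}$, the second equation in (4.1) gives

$$\int_{-\infty}^\sigma(\beta_\sigma^2+9\sin^2\beta)\,d\sigma+6(1-\cos\beta(\sigma))=\int_{-\infty}^\sigma\ell^2h^2d\sigma\le C\varepsilon^2.$$

Hence $|\beta|\le C\varepsilon$ and $1/2\le p\le2$. So $r$ is a coordinate, $\partial_\sigma=p\mathsf D$, and the first group of bounds follows.

The normal velocity is $v=rp\,\alpha_t$. Put $u=r^{3/2}\alpha$. By (4.4), $\int_0^1\!\int_0^{R/4}u_t^2\,dr\,dt\le C\varepsilon^2$. So at each time $|\alpha(r_1)|\le C\varepsilon$ for some $r_1\in[1,2]$. The first equation in (4.1) reads

$$\mathsf D\alpha=-\frac{\sin\alpha\cos\alpha}{1+\cos^2\alpha}+O(\varepsilon).$$

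The intervals $[-C\varepsilon,\pi+C\varepsilon]$ and $[-C\varepsilon,C\varepsilon]$ are invariant as $r$ increases. The solution starts in the first, since $\alpha(0)=\pi/2$, and lies in the second for $r\ge r_1$. For $r\le r_1$, integrate $|\mathsf D\alpha|\le|\alpha|/2+C\varepsilon$ backwards to get $|\alpha|\le C\varepsilon r^{-1/2}$.

Finally, let $\gamma(r)$ be a cutoff between $R/8$ and $R/4$. Multiply the third equation in (4.1) by $\gamma^2h$ and integrate in $\sigma$. There is no boundary term, since $H$ vanishes at the pole by symmetry. By (4.2) and (4.4),

$$\int\big((\gamma h)_\sigma^2+(\gamma h)^2\big)d\sigma\le C\int_{f_t^{-1}(B_{R/2})}|V|^2+C\varepsilon^2+C\varepsilon^2\sup|\gamma h|^2.$$

The last term is absorbed by the one-dimensional Sobolev inequality. Now use (4.4) again. ∎

These bounds do not depend on the size of the curvature at the pole. The same is true of the next estimate.

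**Lemma 4.2.** *Let $\zeta\in C_c^\infty(-R/8,R/8)$ be odd, and put $\|\zeta\|_*=\sup_r(1+|r|)^5\sum_{i\le4}|\zeta^{(i)}(r)|$. Then*

$$\Big|\int_0^\infty(u_t\zeta+u\zeta'''')\,dr\Big|\le C\varepsilon(\varepsilon+Y)\|\zeta\|_*.$$

**Proof.** Let $\|\zeta\|_*=1$, and put $\xi_0=r^{-1/2}\zeta$, $\xi_1=r^{1/2}\zeta''$ and $\xi_2=(3-2\mathsf D)\xi_1$. Then

$$(4\mathsf D^2-1)\xi_0=4r\xi_1,\qquad(1-2\mathsf D)\xi_2=4r^{5/2}\zeta''''.$$

Since $\zeta$ is odd,

$$|\xi_0|+|\mathsf D\xi_0|\le Cr^{1/2}(1+r)^{-5},\qquad|\xi_1|+|\xi_2|\le Cr^{3/2}(1+r)^{-5}.$$

In particular no boundary terms arise below. With $w=\alpha^2+\beta^2$, Lemma 4.1 gives

$$\|w\xi_0\|+\|w\mathsf D\xi_0\|+\|w\xi_1\|\le C\varepsilon,\qquad\langle w,|\xi_2|\rangle\le C\varepsilon^2.$$

The third equation in (4.1) is $4r^{3/2}u_t=-\mathsf D(p\mathsf Dh)+Uh/p$. We use (4.2) and $\langle r^2|h|^3,|\xi_0|\rangle\le C\sup|h|\,\|rh\|^2\le C\varepsilon^2Y$ to obtain

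$$4\int u_t\zeta\,dr=2\langle\mathsf Dh,\mathsf D\xi_0\rangle+\tfrac12\langle h,\xi_0\rangle+O(\varepsilon Y)=-\langle2rh,\xi_1\rangle+O(\varepsilon Y).$$

The second equation gives $2rh=(2\mathsf D+3)\beta+O\big(w(|\mathsf D\beta|+|\beta|)\big)$. Hence

$$\langle2rh,\xi_1\rangle=\langle\beta,\xi_2\rangle+O(\varepsilon^2).$$

The first gives $\beta=(2\mathsf D+1)\alpha+O(w)$. Hence

$$\langle\beta,\xi_2\rangle=\langle\alpha,(1-2\mathsf D)\xi_2\rangle+O(\varepsilon^2)=4\int u\zeta''''\,dr+O(\varepsilon^2).$$

Combining the three identities proves the lemma. ∎

### 4.3 Estimating the lifespan from above

Let $k_t(r)=t^{-1/4}k(t^{-1/4}r)$ be the kernel of $\partial_t+\partial_r^4$ on $\mathbb R$. The function $k$ is even, belongs to the Schwartz class, and solves $4k'''=rk$.

**Lemma 4.3.** *There is $C_1$ such that for every large $\varrho$ some $\varphi\in C_c^\infty(4\varrho,6\varrho)$ satisfies $\|\varphi\|_{W^{2,2}}\le1$ and*

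$$\int\varphi k'\,dr=\omega:=\exp(-C_1\varrho^{4/3}).$$

**Proof.** For $r\ge1$, the nonzero vector $(k,r^{-1/3}k',r^{-2/3}k'')$ solves a linear system with coefficients $O(r^{1/3})$. Its length is therefore at least $\exp(-Cr^{4/3})$.

The function $y(x)=k(5\varrho+\varrho^{-1/3}x)$ solves $4y'''=(5+\varrho^{-4/3}x)y$ on $[0,1]$. The limit equation as $\varrho\to\infty$ has no nonzero constant solution. By compactness, $|(y,y',y'')(0)|$ is at most a constant times the norm of $y'$ in the dual of $W_0^{2,2}(0,1)$. Undoing the scaling costs a power of $\varrho$. Finally multiply the test function by a number in $(0,1]$ to obtain equality. ∎

**Proof of the upper bounds in Theorem 0.3.** Let $\varrho$ be large and take $\varphi,\omega$ from Lemma 4.3. Put

$$\tau=\omega^4,\qquad\varepsilon=\omega^{26},\qquad\lambda=\omega^{28}.$$

We claim that the sphere constructed in Section 4.1 has $T\le1$ once $R$ is large enough. Suppose that $T>1$.

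Fix an odd $\zeta_*\in C_c^\infty(-1,1)$ with $\zeta_*\ge0$ on $(0,1)$ and $\int_0^1r\zeta_*\,dr=1$. Let

$$\zeta(r,1)=\tau^{-2}\zeta_*(r/\tau),\qquad\zeta(\cdot,t)=k_{1-t}*\zeta(\cdot,1).$$

Then $\zeta$ is odd, $\zeta_t=\zeta''''$, and $\|\zeta(\cdot,t)\|_*\le C\tau^{-6}$. By Taylor's formula, $\zeta(\cdot,0)=-2k'+O(\tau^2)$ in every Schwartz seminorm.

Cut $\zeta$ off between $R/16$ and $R/8$, and integrate Lemma 4.2 over $0\le t\le1$. Since $|u|\le Cr^{3/2}$ and $\zeta$ decays rapidly, the cutoff errors tend to zero as $R\to\infty$. For large $R$ we get

$$\int u\zeta\,dr\,\Big|_{t=1}\le\int u\zeta\,dr\,\Big|_{t=0}+C\varepsilon^2\tau^{-6}\le C\lambda-2\varepsilon\omega+C\varepsilon\tau^2+C\varepsilon^2\tau^{-6}.$$

The bound $\alpha\ge-C\varepsilon$ shows that the left side is at least $-C\varepsilon\tau^{1/2}$. Hence

$$2\omega\le C\big(\lambda/\varepsilon+\tau^{1/2}+\varepsilon\tau^{-6}\big)\le C\omega^2,$$

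which is false for large $\varrho$. This proves $T\le1$.

We next bound the initial concentration. A closed ball of radius $\varrho$ that meets $B_\varrho$ lies in $B_{3\varrho}$. There the surface consists of the parabola and a flat sheet, so by (4.3) the ball carries curvature at most $4\pi-\lambda^2/\varrho$. Every other such ball carries at most $C\varepsilon^2+C\varrho^2/R^2$. Thus

$$\chi(\varrho,0)\le4\pi-\delta,\qquad\delta=\varrho^{-1}\exp(-56C_1\varrho^{4/3}).$$

A Willmore flow in $\mathbb R^4$ is also a Willmore flow in $\mathbb R^n$. After scaling we obtain, for all small $\delta>0$,

$$\mathcal T_n(4\pi-\delta)\le\varrho^{-4}\le C|\log\delta|^{-3}.$$

Since $\mathcal T_n$ is nonincreasing, it vanishes on $[4\pi,\infty)$.

Finally, fix one of these singular spheres. It satisfies $\chi(s,0)\le Cs^2$ for all $s>0$. Dilating it by $1/s$, where $Cs^2=x$, gives $\mathcal T_n(x)\le Cx^{-2}$ for every $x>0$. The two bounds together complete the proof. ∎
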